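\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate,hyperref}

\def\bA{\mathbb{A}}
\def\bC{\mathbb{C}}
\def\bF{\mathbb{F}}
\def\bG{\mathbb{G}}
\def\bP{\mathbb{P}}
\def\bZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\barM{\overline{\cM}}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
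\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Unirationality of 6-Selmer spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every component of the moduli space of 6-Selmer classes of elliptic curves of height $d\ge7$ over $\bC(t)$ is unirational. The corresponding statement for $n$-Selmer classes with $n\le5$ comes from the classical models of genus one curves of degree $n$, and no such model is known for $n=6$. We replace it by an open embedding of the stack of genus one curves of degree 6 into a stack of equivariant $E_8$-bundles on the elliptic curve with an automorphism of order 6.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Selmer spaces of elliptic curves}

An elliptic curve of height $d$ over $\bC(t)$ has a Weierstrass equation $y^2=x^3+ax+b$, with $a\in H^0(\bP^1,\cO(4d))$ and $b\in H^0(\bP^1,\cO(6d))$. Let $W_d$ be the space of pairs $(a,b)$ for which $4a^3+27b^2$ has $12d$ distinct zeros. The $n$-Selmer group of such a curve is isomorphic to $(\bZ/n)^{12d-4}$, and these groups are the fibers of a finite \'etale cover
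\begin{equation*}
\Sel_{n,d}\to W_d,
\end{equation*}
the \textit{$n$-Selmer space}. A point of $\Sel_{n,d}$ is a genus one fibration over $\bP^1$ without multiple fibers, together with a Weierstrass equation for its Jacobian and a divisor class of degree $n$ on its generic fiber.

Over finite fields, the point counts of these spaces govern the average size of the $n$-Selmer group. This average is expected to be the sum of the divisors of $n$, see \cite{bs5,pr}, and the number of components agrees with the prediction.

\begin{thm}\cite{djf,landesman}\label{components}
Let $d\ge2$. For each divisor $m$ of $n$, exactly $m$ irreducible components of $\Sel_{n,d}$ consist of classes of order $m$.
\end{thm}

\subsection{Parametrizations from genus one models}

The birational geometry of the components is understood when $n\le5$. Genus one curves of degree $2,3,4,5$ are given, respectively, by binary quartics, ternary cubics, pairs of quaternary quadrics, and $5\times5$ alternating matrices of linear forms. The coefficients can be chosen freely. This is the starting point of the theorems of Bhargava-Shankar \cite{bs2,bs3,bs4,bs5} on the average size of $n$-Selmer groups for $n\le5$. Over function fields, we have for example the following.

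\begin{thm}\cite{dejong,hln}\label{classical}
Let $n=2$ or $3$. Every point of $\Sel_{n,d}$ is represented by a $\PGL_n$-bundle on $\bP^1$ and a section of the associated bundle of binary quartics twisted by $\cO(2d)$ if $n=2$, or of ternary cubics twisted by $\cO(d)$ if $n=3$.
\end{thm}

There are only countably many $\PGL_n$-bundles on $\bP^1$. Hence each component of $\Sel_{2,d}$ or $\Sel_{3,d}$ is dominated by an open subset of a vector space, that is, it is unirational.

The list of free models stops at $n=5$. A 6-Selmer class can be described as a binary quartic and a ternary cubic with the same invariants, as in Fisher's work on 6-descent \cite{fisher}. In height $d$, this amounts to $10d+2$ equations of degrees 4 and 6 in roughly $20d$ unknowns. To our knowledge, the Kodaira dimension of a component of classes of order 6 had not been determined for large $d$.

\subsection{New results}

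We prove that unirationality persists for $n=6$.

\begin{thm}\label{main_thm}
Let $d\ge7$. Then every irreducible component of $\Sel_{6,d}$ is unirational. In particular, it has Kodaira dimension $-\infty$.
\end{thm}

In the range $2\le d\le6$, the proof applies to all but eleven components in total, and we do not settle these eleven. We also make no claim about rationality, or about the average size of 6-Selmer groups.

The parametrization comes from a new description of genus one curves of degree 6. Let $\cE\to\barM_{1,1}$ be the smooth locus of the universal curve, and let $\cS_n$ be the classifying stack of $\cE[n]$ over $\barM_{1,1}$. This is the stack of irreducible, at worst nodal curves of arithmetic genus one with a polarization of degree $n$, and Selmer classes correspond to maps $\bP^1\to\cS_n$. For $n\le5$, the classical models embed $\cS_n$ as an open substack of the quotient of a vector space by a reductive group. For $n=6$, we use a stack of bundles instead. Put
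\begin{equation*}
\zeta=e^{2\pi i/6},\qquad \Sigma=\bC/\bZ[\zeta],\qquad \Gamma=\langle\zeta\rangle\subset\Aut(\Sigma).
\end{equation*}

\begin{thm}\label{structure_thm}
There is a connected component $\cB$ of the stack of $\Gamma$-equivariant $E_8$-bundles on $\Sigma$, and an open substack $\cB^\circ\subset\cB$ with complement of codimension at least 2, such that $\cB^\circ\cong\cS_6$.
\end{thm}

The curve $\Sigma$ is fixed throughout, and the modulus of the genus one curve is carried by the bundle. The link between the two is that $\Sigma$ is isomorphic to the modular curve $X(6)$.

\subsection{Summary of proof}

The argument has three steps.
\begin{itemize}
\item \underline{Step 1 (\S\ref{family_section}):} The group $\Gamma$ has orbits of sizes 6, 3 and 2 on $\Sigma$. Their Fourier-Mukai transforms combine to give an equivariant bundle for $\SL_6\times\SL_3\times\SL_2$, up to a central subgroup, and hence for $E_8$. The free orbit moves in one parameter. We show that the resulting family has $\SL_2(\bZ/6)$ as its group of Weyl symmetries.

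\item \underline{Step 2 (\S\ref{comparison_section}):} We deduce that the family sweeps out a gerbe over $\barM_{1,1}$ banded by $\cE[6]$, which is necessarily trivial. Heinloth's computation of Picard groups of stacks of parahoric bundles \cite{heinloth} shows that no divisor of $\cB$ has been missed. This proves Theorem \ref{structure_thm}.

\item \underline{Step 3 (\S\ref{curves_section}, \S\ref{final_section}):} A map $\bP^1\to\cB$ is an equivariant bundle on $\Sigma\times\bP^1$. We produce such bundles from a constant one by modifications along finitely many lines $\{x\}\times\bP^1$. The modifications depend on free parameters, and they account for all six components of classes of order 6.
\end{itemize}

Step 1 uses the spectral construction of bundles on elliptic curves, see \cite{fmw}. The Weyl group computation there is an instance of the coinvariant representations studied by Reeder \cite{reeder}. The point of view of Step 2 on Selmer classes is that of Ho-Le Hung-Ng\^o \cite{hln}. The idea of viewing a bundle on a product through both projections, used in Step 3, is familiar from the study of instantons \cite{atiyah,bfg}.

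\subsection{Conventions}

The ground field is $\bC$. We write $G$ for the simple group of type $E_8$, which is both simply connected and adjoint, and $\mathfrak g$ for its Lie algebra. The origin of $\Sigma$ is $o$, and we identify $x\in\Sigma$ with $L_x=\cO(x-o)\in\Pic^0(\Sigma)$. We put $\varpi=2\sqrt{-3}\in\bZ[\zeta]$, so that the kernel $\Sigma[\varpi]$ has 12 points. The $m$-th cyclotomic polynomial is $\Phi_m$.

\section{Preliminaries}

\subsection{The sheaf $\cE[n]$}\label{sheaf_section}

The group scheme $\cE[n]$ is \'etale and separated over $\barM_{1,1}$. As a sheaf, it is the direct image of its restriction to $\cM_{1,1}$, and its stalk at the nodal curve has order $n$.

A point of $W_d$ defines a map $h:\bP^1\to\barM_{1,1}$, and $h^*\cE$ is the N\'eron model of the corresponding elliptic curve. The fiber of $\Sel_{n,d}$ over this point is $H^1(\bP^1,h^*\cE[n])$, the set of isomorphism classes of lifts of $h$ to $\cS_n$. An elliptic surface of positive height with irreducible fibers has no non-zero torsion section, so $H^0(\bP^1,h^*\cE[n])=0$.

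\begin{lem}\label{gerbe_trivial}
We have $H^*(\barM_{1,1},\cE[n])=0$. In particular, every gerbe over $\barM_{1,1}$ banded by $\cE[n]$ is isomorphic to $\cS_n$.
\end{lem}

\begin{proof}
Let $\rho:\bA^3=\{y^2=x^3+ax+b\}\to\bA^2$ be the affine Weierstrass family, and let $\cF=R^1\rho_!(\bZ/n)$. We have $\barM_{1,1}=[(\bA^2-0)/\bG_m]$, and the pullback of $\cE[n]$ to $\bA^2-0$ is isomorphic to $\cF$.

The fibers of $\rho$ are irreducible affine curves, so $R^0\rho_!(\bZ/n)=0$ and $R^2\rho_!(\bZ/n)=\bZ/n$. The Leray spectral sequence for $H^*_c(\bA^3,\bZ/n)$ then gives $H^*_c(\bA^2,\cF)=0$. The sheaf $\cF$ is equivariant for an action of $\bG_m$ which contracts $\bA^2$ to the origin. Therefore $H^*(\bA^2,\cF)=\cF_0=0$ and $H^*_{\{0\}}(\bA^2,\cF)=H^*_c(\bA^2,\cF)=0$. It follows that $H^*(\bA^2-0,\cF)=0$, and so the equivariant cohomology vanishes as well.
\end{proof}

\subsection{The modular curve of level 6}

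Let $Y(6)\subset X(6)$ be the complement of the cusps. Then $\cM_{1,1}=[Y(6)/\SL_2(\bZ/6)]$, and the restriction of $\cE[6]$ is associated to the standard representation.

\begin{lem}\label{X6}
There is an isomorphism $X(6)\cong\Sigma$ which takes the set of cusps to $\Sigma[\varpi]$ and the group $\SL_2(\bZ/6)/\pm1$ to the group of affine transformations $\Sigma[\varpi]\rtimes\Gamma$.
\end{lem}

\begin{proof}
The curve $X(6)$ has genus one. The group $\SL_2(\bZ/6)/\pm1$ has order 72 and acts faithfully. It is transitive on the cusps, with cyclic stabilizers of order 6. Taking a cusp as the origin thus identifies $X(6)$ with $\Sigma$. The translations in the group form a $\bZ[\zeta]$-submodule of $\Sigma$ of order 12, and $(\varpi)$ is the only ideal of norm 12.
\end{proof}

\subsection{Equivariant bundles}\label{equivariant_section}

The quotient $\Sigma/\Gamma$ is a projective line. There are three non-free orbits,
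\begin{equation*}
\{o\},\qquad Z_3=\Sigma[2]-o,\qquad Z_2=\Sigma[\sqrt{-3}]-o,
\end{equation*}
of sizes $1,3,2$, with stabilizers of orders $6,2,3$.

The stack of $\Gamma$-equivariant $G$-bundles on $\Sigma$ is smooth. At a bundle $P$, its infinitesimal automorphisms and deformations are $H^0(\ad P)^\Gamma$ and $H^1(\ad P)^\Gamma$. For $x\in\Sigma$, the action of the stabilizer $\Gamma_x$ on the fiber of $P$ gives a conjugacy class of homomorphisms $\Gamma_x\to G$. This is the \textit{local type} of $P$ at $x$, and it is locally constant in families. Its centralizer $G_x$ is reductive, and it is connected because $G$ is simply connected. Since $\ad P$ is self-dual, the Riemann-Roch formula on $[\Sigma/\Gamma]$ reads
\begin{equation}\label{RR}
\dim H^1(\ad P)^\Gamma-\dim H^0(\ad P)^\Gamma=-248+\frac12\sum_x(248-\dim G_x),
\end{equation}
where $x$ runs over representatives of the three non-free orbits.

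The bundles with the same local types as $P$ are equivalent to torsors under a parahoric Bruhat-Tits group scheme $\cG$ on $\Sigma/\Gamma$, see \cite{balaji}. Here $\cG$ is the invariant direct image of the group scheme of automorphisms of $P$, and the reductive quotients of its fibers are the groups $G_x$. We need the following special case of Heinloth's results on such torsors.

\begin{thm}\cite[Theorems 2 and 3]{heinloth}\label{heinloth_thm}
The stack of equivariant $G$-bundles with the same local types as $P$ is connected. If every $G_x$ is semisimple, then its Picard group is $\bZ$.
\end{thm}

\subsection{A subgroup of $E_8$}\label{subgroup_section}

The group $G$ contains the subgroup of maximal rank
\begin{equation*}
H=(\SL_6\times\SL_3\times\SL_2)/\mu_6,
\end{equation*}
where $\mu_6$ consists of the triples of scalars with product 1. The center of $H$ has order 6. Let $T\subset H$ be the diagonal torus, $\Lambda$ its character lattice, and $W$ the Weyl group of $G$. The lattice $\Lambda$ is even and unimodular.

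Denote the weights of the three standard representations by $e_i$, $f_k$, $g_l$, with $i\in\bZ/6$, $k\in\bZ/3$, $l\in\bZ/2$. The roots of $G$ are the roots $e_i-e_{i'}$, $f_k-f_{k'}$, $g_l-g_{l'}$ of $H$, together with
\begin{equation}\label{roots}
\pm(e_i+f_k+g_l),\qquad \pm(e_i+e_{i'}-f_k),\qquad e_i+e_{i'}+e_{i''}+g_l,
\end{equation}
where $i,i',i''$ are distinct. Let $c_6,c_3,c_2\in W$ increase the indices $i,k,l$, respectively, by one. The product $w=c_6c_3c_2$ has characteristic polynomial $\Phi_2^2\Phi_3^2\Phi_6$. In particular, $1-w$ is an isogeny of $T$, and its kernel $T^w$ has order 36.

\section{A family of equivariant $E_8$-bundles}\label{family_section}

\subsection{Construction}\label{construction_section}

Let $Y=\Sigma-\Sigma[\varpi]$, on which $\Gamma$ acts freely, and let
\begin{equation*}
A=(Y\cup\{o\})/\Gamma\subset\Sigma/\Gamma.
\end{equation*}
We write $\infty\in A$ for the image of $o$. For $u\in A$, let $Z_6(u)$ be the scheme-theoretic fiber of $\Sigma\to\Sigma/\Gamma$ over $u$.

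The Poincar\'e bundle on $\Sigma\times\Sigma$ is invariant under the diagonal action of $\Gamma$. Linearize it so that $\Gamma$ acts trivially on the fiber at $(o,o)$. If $Z$ is an invariant effective divisor of degree $m$, then the Fourier-Mukai transform \cite{mukai} of $\cO_Z$ is an equivariant vector bundle of rank $m$. Its fiber at $o$ is $H^0(\cO_Z)$, and it is an iterated extension of the line bundles $L_x$ for $x\in Z$. It is their direct sum if $Z$ is reduced.

Let $V_6(u),V_3,V_2$ be the bundles obtained from $Z_6(u),Z_3,Z_2$. The points of each divisor sum to zero, so the determinants are trivial. As $\Pic(A)=0$, they are also trivial in the family over $A$. The generator of $\Gamma$ acts on $\det V_m$ by the sign of an $m$-cycle, as one sees on the fiber at $o$. Multiply its action on $V_m$ by $e^{\pi i(m-1)/m}$, so that it has determinant 1. The sixth power of the rescaled action on $(V_6,V_3,V_2)$ is $(-1,1,-1)$, which is trivial in $H$. We have therefore constructed a family of equivariant $H$-bundles.

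\begin{defn}
For $u\in A$, let $P_u$ be the induced equivariant $G$-bundle. Let $\cB$ be the stack of equivariant $G$-bundles with the same local types as the $P_u$.
\end{defn}

Fix $p\in Z_3$ and $q\in Z_2$. For $x\in\Sigma$, define $\xi_x\in\Hom(\Lambda,\Sigma)$ by
\begin{equation*}
e_i\mapsto\zeta^ix,\qquad f_k\mapsto\zeta^kp,\qquad g_l\mapsto\zeta^lq.
\end{equation*}
Then $\xi_x\circ w=\zeta\xi_x$. If $x\in Y$ lies over $u$, then $P_u$ is induced from the $T$-bundle of degree zero classified by $\xi_x$. The action of $\Gamma$ preserves the resulting reduction to the normalizer $N(T)$, and its generator acts on $T$ through $w$.

\begin{lem}\label{regular}
If $x\in Y$, then $\xi_x$ vanishes on no root. The roots on which $\xi_o$ vanishes are exactly the $e_i-e_{i'}$.
\end{lem}

\begin{proof}
The values of $\xi_x$ on the roots of $\SL_3\times\SL_2$ are non-zero constants. Its values on the $e_i-e_{i'}$ and on the three kinds of roots in \eqref{roots} have the forms
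\begin{equation*}
\beta_0x,\qquad \beta_1x+p'+q',\qquad \beta_2x+p',\qquad \beta_3x+q',
\end{equation*}
with $p'\in Z_3$ and $q'\in Z_2$. Up to units of $\bZ[\zeta]$, we have $\beta_0\in\{1,\sqrt{-3},2\}$, $\beta_1=1$, $\beta_2\in\{0,1,\sqrt{-3}\}$ and $\beta_3\in\{0,1,2\}$. In each case, vanishing forces $\varpi x=0$. At $x=o$, only the first expression vanishes.
\end{proof}

\subsection{Deformations and local types}

\begin{lem}\label{etale}
The map $A\to\cB$ is \'etale. In particular, $\dim\cB=1$.
\end{lem}

\begin{proof}
Let $\mathfrak t'$ be the diagonal subalgebra of $\mathfrak{sl}_3\oplus\mathfrak{sl}_2$. By Lemma \ref{regular},
\begin{equation*}
\ad P_u=\End_0V_6(u)\oplus(\mathfrak t'\otimes\cO_\Sigma)\oplus N,
\end{equation*}
where $N$ is an iterated extension of non-trivial line bundles of degree zero, and so has no cohomology. The characters of $\Gamma$ on $\mathfrak t'$ have orders 2 and 3, while those on $H^0(\cO_\Sigma)$ and $H^1(\cO_\Sigma)$ have orders 1 and 6. Hence the middle summand has no invariant cohomology.

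Put $Z=Z_6(u)$. The Fourier-Mukai transform is an equivalence, so $H^0(\End V_6(u))=H^0(\cO_Z)$ and $H^1(\End V_6(u))=H^0(\cO_Z(Z))$. The second identification is the Kodaira-Spencer map for deformations of $Z$. The invariants in the first space are the scalars, and the invariants in the second are $T_uA$. Removing the trace summand $\cO_\Sigma$, we obtain $H^0(\ad P_u)^\Gamma=0$ and $H^1(\ad P_u)^\Gamma=T_uA$.
\end{proof}

\begin{lem}\label{semisimple}
For bundles in $\cB$, all of the groups $G_x$ are semisimple. Hence $\cB$ is irreducible and $\Pic(\cB)\cong\bZ$.
\end{lem}

\begin{proof}
At $o$, the generator of $\Gamma$ acts by an element $\sigma\in H$. Write its eigenvalues as powers of $e^{2\pi i/12}$. The exponents modulo 12 are the odd residues $a$ on $V_6$, the residues $b\in\{0,4,8\}$ on $V_3$, and the residues $c\in\{3,9\}$ on $V_2$. Conjugate $\sigma$ into $T$, and for this proof only, label the weights $e_a,f_b,g_c$ by these exponents.

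We count the roots of $G_o$, which are the roots on which $\sigma$ is trivial. No root of $H$ occurs. The first kind in \eqref{roots} contributes $2\cdot6$, since $a$ is determined by $(b,c)$. The second contributes $2\cdot9$, since nine pairs of odd residues have sum divisible by 4. The third contributes 8, since eight triples of odd residues have sum divisible by 3. Thus $\dim G_o=8+38=46$.

The roots of $G_o$ include
\begin{equation*}
e_{-b-c}+f_b+g_c,\qquad e_{-b-3}+e_{-b-9}-f_b,\qquad e_{-c}+e_{-c-4}+e_{-c-8}+g_{-c}.
\end{equation*}
Modulo those of the first form, the other two are congruent to $-3f_b$ and $-4g_c$. Therefore these roots span $\Lambda\otimes\mathbb Q$, and $G_o$ is semisimple.

By \eqref{RR} and Lemma \ref{etale}, the dimensions of the three centralizers add up to 246. So the two remaining ones add up to 200. By the classification of elements of finite order \cite[Chapter 8]{kac}, the centralizer of an element of $G$ of order dividing 2 has dimension at least 120, with equality only in type $D_8$. For order dividing 3 the minimum is 80, attained only in type $A_8$. Both minima must occur here. The last assertion now follows from Theorem \ref{heinloth_thm} and the smoothness of $\cB$.
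\end{proof}

\subsection{Weyl group symmetries}

For $m=2,3,6$, let $\Lambda_m\subset\Lambda$ be the kernel of $\Phi_m(w)$. These primitive sublattices are mutually orthogonal, of ranks $2,4,2$. The lattice $\Lambda_2$ contains the six roots $\pm(g_0-g_1)$ and $e_i+e_{i+2}+e_{i+4}+g_l$. The lattice $\Lambda_3$ contains the 24 roots $f_k-f_{k'}$ and $\pm(e_i+e_{i+3}-f_k)$. Since $A_2$ and $D_4$ have no proper even overlattices, we get
\begin{equation*}
\Lambda_2\cong A_2,\qquad\Lambda_3\cong D_4.
\end{equation*}
The polynomials $\Phi_2$ and $\Phi_3$ generate the unit ideal over $\bZ$, so $\Lambda':=\Lambda_6^\perp$ is equal to $\Lambda_2\oplus\Lambda_3$.

\begin{lem}\label{centralizer}
We have $T^w\cong(\bZ/6)^2$. The action of the centralizer $Z_W(w)$ on $T^w$ induces an isomorphism $Z_W(w)/\langle w\rangle\cong\SL(T^w)$.
\end{lem}

\begin{proof}
Identify $\Lambda$ with the cocharacter lattice. The $w$-fixed subgroups of the subtori defined by $\Lambda_2$ and $\Lambda_3$ have orders 4 and 9. Hence
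\begin{equation*}
T^w\cong\Lambda_2/2\Lambda_2\oplus\Lambda_3/(1-w)\Lambda_3\cong\bF_2^2\oplus\bF_3^2.
\end{equation*}
The lattice $\Lambda_6$ is a $\bZ[\zeta]$-module of rank one, so every element of $Z_W(w)$ acts on it as a unique power of $w$. Thus $Z_W(w)=\langle w\rangle\times C_0$, where $C_0$ fixes $\Lambda_6$ pointwise. The pointwise stabilizer of $\Lambda_6$ in $W$ is generated by reflections, so it is $W(A_2)\times W(D_4)$.

The first factor commutes with $w$ and maps isomorphically to $\SL(\Lambda_2/2\Lambda_2)$. For the second, we use the standard identification of $D_4$ with the ring $\cO_{\mathbb H}$ of Hurwitz quaternions. Up to conjugacy, an isometry with minimal polynomial $\Phi_3$ is left multiplication by a unit $\omega$ of order 3. Its centralizer in $\Aut(D_4)$ is $\langle\omega\rangle\times\cO_{\mathbb H}^\times$, with the second factor acting on the right. The subgroup $W(D_4)$ is the kernel of the action on $D_4^*/D_4$, on which $\omega$ has order 3. Hence the centralizer of $\omega$ in $W(D_4)$ is a complement to $\langle\omega\rangle$. Finally, $\cO_{\mathbb H}/(1-\omega)\cO_{\mathbb H}$ is the simple right module of $\cO_{\mathbb H}/3\cong M_2(\bF_3)$, and reduction modulo 3 identifies $\cO_{\mathbb H}^\times$ with $\SL_2(\bF_3)$. Thus $C_0\cong\SL_2(\bF_2)\times\SL_2(\bF_3)=\SL(T^w)$.
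\end{proof}

The map $x\mapsto\xi_x$ is a closed embedding, because $\xi_x(e_0+f_0+g_0)=x+p+q$. Let $X\cong\Sigma$ be its image in $\Hom(\Lambda,\Sigma)$, and let $C\subset Z_W(w)$ be the stabilizer of $X$. Note that $c_6\in C$ acts on $X$ as a generator of $\Gamma$.

\begin{prop}\label{weyl_prop}
The group $C$ maps isomorphically to $\SL(T^w)$ and preserves $Y\subset X$. There is an isomorphism $[Y/C]\cong\cM_{1,1}$ under which the local system associated to $T^w$ corresponds to $\cE[6]$.
\end{prop}

\begin{proof}
The group $Z_W(w)$ acts on $\widetilde X=\{\xi\in\Hom(\Lambda,\Sigma):\xi\circ w=\zeta\xi\}$. As $\Lambda/\Lambda'\cong\bZ[\zeta]$, the non-empty fibers of the restriction $\widetilde X\to\Hom(\Lambda',\Sigma)$ are copies of $\Sigma$, and $X$ is one of them.

Every $\xi\in\widetilde X$ kills $\Phi_6(w)\Lambda$. By unimodularity, $\Lambda$ projects onto $\Lambda_2^*\oplus\Lambda_3^*$, so $\Phi_6(w)\Lambda=3\Lambda_2^*\oplus2\Lambda_3^*$. The restriction of $\xi$ to $\Lambda'$ is therefore a $\bZ[\zeta]$-linear map to $\Sigma$ from
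\begin{equation*}
\Lambda_2/3\Lambda_2^*\oplus\Lambda_3/2\Lambda_3^*\cong\bF_3\oplus\bF_4\cong\bZ[\zeta]/(\varpi).
\end{equation*}
For $\xi\in X$, this map is non-zero on both summands, hence injective. There are six injective linear maps, and $\langle w\rangle$ permutes them simply transitively. It follows that $Z_W(w)=\langle w\rangle\times C$. By Lemma \ref{centralizer}, $C\cong\SL(T^w)$, a group of order 144.

Suppose that $c\in C$ fixes $\xi_o$. By Lemma \ref{regular}, $c$ preserves the root system of $\SL_6$, and hence those of $\SL_3$ and $\SL_2$. On each of the three it commutes with the Coxeter element, so it is a power of that element up to sign. The signs on the first two agree, because $c$ preserves the roots \eqref{roots}. Thus $c=\pm c_6^ic_3^kc_2^l$. To fix the values of $\xi_o$ on the roots of $\SL_3$, we need $k=0$. To fix its values on the roots of $\SL_2$, the sign must be $(-1)^l$. So the stabilizer of $\xi_o$ has order at most 12, and its orbit has at least 12 points.

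Every point of this orbit vanishes on some root. By Lemma \ref{regular}, the orbit is exactly $\Sigma[\varpi]$. Hence $C$ preserves $Y$. As $C$ contains $c_6$, its image in $\Aut(X)$ is all of $\Sigma[\varpi]\rtimes\Gamma$. The kernel has order 2, so it is the center $\pm1$ of $\SL(T^w)$.

Lemma \ref{X6} now gives an isomorphism $Y\cong Y(6)$ which is equivariant for some isomorphism $\SL(T^w)/\pm1\cong\SL_2(\bZ/6)/\pm1$. The latter group is $\mathfrak S_3\times\mathfrak A_4$, and its automorphism group is $\mathfrak S_3\times\mathfrak S_4=\PGL_2(\bZ/6)$. The isomorphism of groups is therefore induced by a basis of $T^w$. With this basis, $[Y/C]=[Y(6)/\SL_2(\bZ/6)]$, and $T^w$ is the standard representation.
\end{proof}

\section{Comparison with genus one curves}\label{comparison_section}

We now prove Theorem \ref{structure_thm}. Let $\cU\subset\cB^\circ\subset\cB$ be the images of $A-\infty$ and of $A$. By Lemma \ref{etale}, they are open Deligne-Mumford substacks of dimension 1.

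\subsection{Smooth curves}

\begin{lem}\label{open_gerbe}
The stack $\cU$ is a gerbe over $[Y/C]\cong\cM_{1,1}$ banded by $\cE[6]$. The composite $Y/\Gamma=A-\infty\to\cU\to[Y/C]$ is induced by the inclusion $\langle c_6\rangle\subset C$.
\end{lem}

\begin{proof}
We compute the groupoid of the \'etale cover $Y\to\cU$. Write $P_x$ for the bundle over $x\in Y$. By Lemma \ref{regular}, $H^0(\ad P_x)$ is the Lie algebra of $T$. An isomorphism of $G$-bundles $P_x\to P_{x'}$ preserves the subbundles of Cartan subalgebras generated by global sections, so it preserves the reductions to $N(T)$. It therefore determines an element $c\in W$ taking $\xi_x$ to $\xi_{x'}$. If the isomorphism is equivariant, then $c$ commutes with $w$. It then maps the connected component $X$ of $\widetilde X$ to itself, so $c\in C$.

Conversely, let $c\in C$ take $\xi_x$ to $\xi_{x'}$. The isomorphisms of $G$-bundles inducing $c$ form a $T$-torsor, on which the generator of $\Gamma$ acts compatibly with $w$. Since $1-w$ is an isogeny of $T$, the fixed points form a torsor under $T^w$. Thus $Y\times_{\cU}Y\to Y\times C$ is a morphism of \'etale groupoids over $Y$ and a $T^w$-torsor. Conjugation on its kernel $T^w$ is the natural action of $C$. The first assertion now follows from Proposition \ref{weyl_prop}.

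For the second, note that $\bigoplus_iL_{\zeta^ix}$ descends from $Y$ to $Y/\Gamma$ by cyclic permutation of the summands, while $V_3$ and $V_2$ are constant.
\end{proof}

\subsection{Nodal curves}

\begin{lem}\label{extension}
The map $\cU\to\cM_{1,1}$ extends to an \'etale map $\cB^\circ\to\barM_{1,1}$, which takes $P_\infty$ to the nodal curve.
\end{lem}

\begin{proof}
Consider the induced elliptic curve over $A-\infty$. Its $j$-invariant has a simple pole at $\infty$, because $X/\langle c_6\rangle\to X/C$ is unramified there. Its reduction type is therefore $I_1$ or $I_1^*$. The local monodromy on its 6-torsion is generated by $c_6=wc_3^{-1}c_2$. On the 3-torsion $\Lambda_3/(1-w)\Lambda_3$, both $w$ and $c_2$ act trivially, so $c_6$ has order dividing 3. In type $I_1^*$ the order would be 6. Hence the type is $I_1$, and we obtain an \'etale map $A\to\barM_{1,1}$.

This map has a descent datum over a dense open subset of the smooth curve $A\times_{\cB}A$. The descent datum extends, because $\barM_{1,1}$ has finite diagonal.
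\end{proof}

\begin{lem}\label{closed_gerbe}
The stack $\cB^\circ$ is a gerbe over $\barM_{1,1}$ banded by $\cE[6]$.
\end{lem}

\begin{proof}
The relative inertia of $\cB^\circ\to\barM_{1,1}$ is \'etale and separated, and it agrees with $\cE[6]$ over $\cU$. It is therefore a subsheaf of the pullback of $\cE[6]$. The center of $H$ acts on the whole family $P_u$, and it lies in $T^w$. It has order 6, as does the stalk of $\cE[6]$ at the nodal curve. So the relative inertia is all of $\cE[6]$, and the kernel of $\Aut(P_\infty)\to\{\pm1\}$ is the center of $H$.

Since $P_\infty$ is the only point over the nodal curve, it remains to show that $\Aut(P_\infty)\to\{\pm1\}$ is surjective. For this, it suffices to find an automorphism outside the center of $H$.

Let $Q$ be the equivariant $H$-bundle inducing $P_\infty$, and let $\theta\in N(T)$ lift $-1\in W$. Then $\theta$ normalizes $H$ and does not lie in $H$. The twist $Q^\theta$ of $Q$ by $\theta$ is obtained from the duals of $V_6(\infty),V_3,V_2$. Each of these bundles is self-dual: $V_6(\infty)$ is the indecomposable unipotent bundle of rank 6, and $Z_3,Z_2$ are stable under $-1$. Hence $Q^\theta\cong Q$ as non-equivariant bundles.

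No non-trivial line bundle $L$ satisfies $V_6(\infty)\otimes L\cong V_6(\infty)$. So every non-equivariant automorphism of $Q$ lifts to the three vector bundles, and these automorphisms form the group
\begin{equation*}
\big((\mu_6\times\bG_a^5)\times\bG_m^2\times\bG_m\big)/\mu_6\cong\bG_a^5\times\bG_m^3.
\end{equation*}
The generator of $\Gamma$ acts on the torus with finitely many fixed points. Therefore $H^1(\Gamma,\bG_a^5\times\bG_m^3)=0$, and there is an equivariant isomorphism $Q^\theta\cong Q$. Both bundles are reductions of $P_\infty$, and they are distinct reductions because $\theta\notin H$. The isomorphism thus induces an automorphism of $P_\infty$ which does not preserve $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure_thm}]
Lemmas \ref{gerbe_trivial} and \ref{closed_gerbe} give $\cB^\circ\cong\cS_6$. Suppose that $\cB-\cU$ contained two distinct irreducible divisors. By Lemma \ref{semisimple}, some non-zero integral combination of them would be principal, and we would get a non-constant invertible function on $\cU$. This is impossible, because the ring of regular functions on $\cU$ is $\bC[j]$. The only divisor in $\cB-\cU$ is therefore the closure of $P_\infty$, which meets $\cB^\circ$.
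\end{proof}

From now on, we identify $\cB^\circ$ with $\cS_6$.

\section{Rational curves on $\cB$}\label{curves_section}

\subsection{Generically trivial bundles}

A map $f:\bP^1\to\cB$ is given by an equivariant $G$-bundle $\cP$ on $\Sigma\times\bP^1$. Let $\pi:\Sigma\times\bP^1\to\Sigma$ be the projection, let $\cA=\ad\cP$, and write $\cA(-1)$ for its twist by $\cO_{\bP^1}(-1)$.

\begin{defn}
Let $\cR$ be the open substack of the stack of maps $\bP^1\to\cB$ on which $\cP$ is trivial along a general fiber of $\pi$. Let $\cR^\circ\subset\cR$ consist of the maps with image in $\cB^\circ$. For $P\in\cB(\bC)$, let $\cR_P$ parametrize maps $f\in\cR$ together with a \textit{framing}, that is, an isomorphism $f(0)\cong P$.
\end{defn}

\begin{lem}\label{free}
\
\begin{enumerate}[(a)]
\item For each $t\in\bP^1$, the evaluation map $\cR\to\cB$ at $t$ is smooth. The substack $\cR^\circ$ is open and dense in $\cR$.
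\item The space $\cR_P$ is smooth, with tangent space $H^0(\Sigma,R^1\pi_*\cA(-1))^\Gamma$. Its dimension is one sixth of the length of $R^1\pi_*\cA(-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\cR$, we have $\pi_*\cA(-1)=0$, and $R^1\pi_*\cA(-1)$ is a torsion sheaf. Hence $\cA(-1)$ has cohomology only in degree 1, where it is $H^0(R^1\pi_*\cA(-1))$. The invariant cohomology of $\cA(-1)$ controls the deformations of $f$ relative to $f(t)$. This gives the smoothness statements and the tangent space.

It follows that $\cR\times\bP^1\to\cB$ is smooth. By Theorem \ref{structure_thm}, the preimage of $\cB-\cB^\circ$ has codimension at least 2. Its projection to $\cR$ is closed and nowhere dense, which completes (a).

For the dimension, it suffices to show that each $\gamma\ne1$ in $\Gamma$ has trace zero on $H^1(\cA(-1))$. The fixed locus of $\gamma$ is a union of lines $\{x\}\times\bP^1$ with trivial normal bundle. On such a line, the eigenbundles of $\gamma$ in $\cA$ are associated to a $G_x$-bundle. They have degree zero by Lemma \ref{semisimple}, so their twists by $\cO(-1)$ have Euler characteristic zero. The trace vanishes by the holomorphic Lefschetz formula.
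\end{proof}

\subsection{Modifications along lines}

\begin{prop}\label{parametrization}
Let $P\in\cB(\bC)$, let $r\ge0$, and let $0\le\nu_m<m$ for $m=2,3,6$. Put
\begin{equation*}
d=6r+3\nu_2+2\nu_3+\nu_6.
\end{equation*}
Then there are a smooth irreducible rational variety $S$ and a smooth morphism $S\to\cR_P$ with the following properties.
\begin{enumerate}[(i)]
\item The space $\cR_P$ has dimension $10d$ along the image of $S$.
\item The image of $S$ is stable under changes of framing by $\Aut(P)$.
\item For every member of $S$ and $m=2,3,6$, the sheaf $R^1\pi_*\cA$ has length $\nu_m$ at each point of $\Sigma$ with stabilizer of order $m$.
\end{enumerate}
\end{prop}

We first describe the modification along one orbit. Let $x\in\Sigma$ have stabilizer of order $m$. Suppose that either $m>1$ and $1\le\nu<m$, or $m=\nu=1$. Choose a formal coordinate $z$ at $x$ and a formal trivialization of $P$, so that a generator of $\Gamma_x$ acts by $z\mapsto\epsilon z$ and by a constant element $\sigma\in G$. The equivariant automorphisms of $P$ on the punctured formal disc form the group
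\begin{equation*}
L=\{k\in G(\bC((z))):k(\epsilon z)=\sigma k(z)\sigma^{-1}\}.
\end{equation*}
Let $K=L\cap G(\bC[[z]])$. This is an extension of $G_x$ by a pro-unipotent group, so it is connected.

Choose a maximal torus containing $\sigma$ and a root $\alpha$ with $\alpha(\sigma)=\epsilon^{-\nu}$. Such a root exists. For $m=6$, every non-trivial sixth root of unity is already an eigenvalue of $\sigma$ on $\mathfrak{sl}_6$. For $m=2,3$, it is enough that $\sigma\neq1$, which we saw in the proof of Lemma \ref{semisimple}. For $m=1$, any root will do. Let $\varphi:\SL_2\to G$ be the homomorphism attached to $\alpha$, and set
\begin{equation*}
\psi(t)=\varphi\begin{pmatrix}1&tz^{-\nu}\\0&1\end{pmatrix}\quad(t\ne\infty),\qquad
\psi'(t)=\varphi\begin{pmatrix}0&z^{-\nu}\\-z^{\nu}&t^{-1}\end{pmatrix}\quad(t\ne0).
\end{equation*}
Both lie in $L$, and
\begin{equation}\label{transition}
\psi(t)^{-1}\psi'(t)=\varphi\begin{pmatrix}t&0\\-z^{\nu}&t^{-1}\end{pmatrix}\in K.
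\end{equation}

Given $k\in K$, we reglue the constant family $P\times\bP^1$ along $\{x\}\times\bP^1$ as in \cite{bl}, using $k\psi(t)$ for $t\ne\infty$ and $k\psi'(t)$ for $t\neq0$. We do the same along the rest of the orbit by equivariance. By \eqref{transition}, the two modifications agree where both are defined. The local types do not change, so we obtain a map $\bP^1\to\cB$. It lies in $\cR$, and it is framed because $\psi(0)=1$. It depends only on the image of $k$ in a quotient $\overline K$ of $K$ obtained by truncating at a high power of $z$. The group $\overline K$ is a connected linear algebraic group, hence a rational variety.

\begin{lem}\label{local}
At $x$, the sheaves $R^1\pi_*\cA$ and $R^1\pi_*\cA(-1)$ have lengths $\nu$ and $60\nu$. The invariant part of the second stalk is spanned by the variations of $k$, together with the motion of $x$ if $m=1$.
\end{lem}

\begin{proof}
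Work over $\Spec\bC[[z]]\times\bP^1$. The matrix in \eqref{transition} defines an extension
\begin{equation*}
0\to\cO(-1)\to\cV\to\cO(1)\to0
\end{equation*}
whose class is $z^\nu$ times a generator. Decomposing $\mathfrak g$ under $\varphi$ gives $\cA\cong\Sym^2\cV\oplus\cV^{\oplus56}\oplus\cO^{\oplus133}$. From the filtrations of these bundles by line bundles, we find
\begin{align*}
H^1(\cV)&=0, & H^1(\Sym^2\cV)&=\bC[[z]]/z^\nu,\\
H^1(\cV(-1))&=\bC[[z]]/z^\nu, & H^1((\Sym^2\cV)(-1))&=(\bC[[z]]/z^{2\nu})^{\oplus2}.
\end{align*}
For the last group, the connecting map $H^0(\cO(1))\to H^1(\cO(-3))$ is homogeneous of degree 2 in the extension class, and it is invertible when that class is a unit. This gives the two lengths.

Restriction to $t=0$ yields an exact sequence
\begin{equation*}
\mathfrak g[[z]]^{\Gamma_x}\to H^1(\cA(-1))^{\Gamma_x}\to H^1(\cA)^{\Gamma_x}\to0.
\end{equation*}
Changing $k$ alters only the framing of the bundle on $\Spec\bC[[z]]\times\bP^1$. The image of the first map is therefore the space of variations of $k$.

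The space $H^1(\cA)=\bC[[z]]/z^\nu$ has a basis given by the first-order deformations $z^\nu+\delta z^i$ of the extension class, for $0\le i<\nu$. These are eigenvectors for $\Gamma_x$, and the $i$-th is invariant exactly when $i\equiv\nu\pmod m$. If $m>1$, there are no invariants. If $m=1$, there is one basis vector, and it is realized by moving $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{parametrization}]
Away from the non-free orbits, $P$ descends to a $G$-bundle on an open subset of $\Sigma/\Gamma$. A $G$-bundle on a complex curve is generically trivial. So we may trivialize it on a non-empty open set $U\subset\bA^1\subset\Sigma/\Gamma$, with coordinate $v$.

For distinct points $v_1,\ldots,v_r\in U$, modify $P\times\bP^1$ along the corresponding free orbits, with $z=v-v_i$ and $\nu=1$. For each $m$ with $\nu_m>0$, modify it along the orbit with stabilizer of order $m$, with $\nu=\nu_m$. The parameter space $S$ is the product of an open subset of $U^r$ with one group $\overline K$ for each modified orbit. It is smooth, irreducible and rational.

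By Lemma \ref{free}(b), the tangent space of $\cR_P$ is a direct sum of local terms, one for each modified orbit. By Lemma \ref{local}, the differential of $S\to\cR_P$ is surjective, so the map is smooth. An orbit with stabilizer of order $m$ has $6/m$ points. Hence $R^1\pi_*\cA(-1)$ has total length $60d$, which gives (i). Property (iii) is also contained in Lemma \ref{local}. Finally, changing the framing by $\tau\in\Aut(P)$ has the same effect as multiplying each $k$ on the left by the germ of $\tau$. This proves (ii).
\end{proof}

\section{Components of the 6-Selmer space}\label{final_section}

We first choose the base point $P$. The complement $\cR-\cR^\circ$ has countably many irreducible components, and each of them has at most one generically constant value of $f(0)$. Choose $P\in\cU(\bC)$ different from all of these values.

Fix $(r,\nu_2,\nu_3,\nu_6)$ with $d>0$, and let $S$ be as in Proposition \ref{parametrization}. For $s\in S$, let $f_s:\bP^1\to\cB$ be the corresponding map.

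\begin{lem}\label{dominant}
The general map $t\mapsto f_s(t+c)$, for $(s,c)\in S\times\bA^1$, defines a 6-Selmer class of height $d$. These classes fill a dense subset of one component of $\Sel_{6,d}$, and this component is unirational.
\end{lem}

\begin{proof}
By Lemma \ref{free}(a), the image of $S$ has codimension 1 in a component $\cR'$ of $\cR$, and $\dim\cR'=10d+1$. If this image missed $\cR^\circ$, its closure would be a component of $\cR-\cR^\circ$ on which generically $f(0)\cong P$. This is excluded by the choice of $P$. So the general $f_s$ has image in $\cB^\circ=\cS_6$.

Let $\cH_e$ be the stack of maps $\bP^1\to\barM_{1,1}$ of height $e$. It is the quotient by $\bG_m$ of the space of pairs of binary forms of degrees $4e$ and $6e$ with no common zero. Thus it is irreducible of dimension $10e+1$. Since $\cS_6\to\barM_{1,1}$ is \'etale, so is the induced map $\cR'\cap\cR^\circ\to\coprod_e\cH_e$. Comparing dimensions, we see that it lands in $\cH_d$, and it is dominant.

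In particular, the $j$-invariant is non-constant along the general $f_s$. The image of $S\times\bA^1$ in $\cR'$ is therefore not contained in the closure of the image of $S$, so it is dense. The fiber product
\begin{equation*}
S'=(S\times\bA^1)\times_{\cH_d}W_d,
\end{equation*}
taken over the locus where the map to $\cH_d$ is defined, is a $\bG_m$-torsor over a dense open subset of $S\times\bA^1$. It is a rational variety, and it dominates $W_d$. The family of maps to $\cS_6$ lifts $S'\to W_d$ to the finite cover $\Sel_{6,d}$. Hence $S'$ dominates a component.
\end{proof}

\begin{lem}\label{primitive}
The component in Lemma \ref{dominant} consists of classes of order 6.
\end{lem}

\begin{proof}
Let $S^\circ\subset S$ be the open subset on which $f_s$ has image in $\cS_6$ and the discriminant has distinct zeros. These conditions are invariant under translation of $t$, so $S^\circ$ is non-empty by Lemma \ref{dominant}. On $S^\circ\times\bP^1$, we have a torsor under the pullback of $\cE[6]=\cE[2]\times\cE[3]$.

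Suppose that the classes have order less than 6. Then, for $\ell=2$ or $\ell=3$, the $\ell$-primary part of the torsor is trivial on every line $\{s\}\times\bP^1$. On each line it has exactly one section, by \S\ref{sheaf_section}. By proper base change, these sections form a section over $S^\circ\times\bP^1$.

The point $P\in\cS_6(\bC)$ consists of an elliptic curve $E$ and an $E[6]$-torsor. Let $F$ be the $\ell$-primary part of this torsor. Evaluating our section at $t=0$ and using the framing gives a morphism from $S^\circ$ to the finite set $F$. It is constant, because $S^\circ$ is irreducible. On the other hand, changing the framing by a non-zero $\tau\in E[\ell]\subset\Aut(P)$ translates the value by $\tau$. By Proposition \ref{parametrization}(ii), the new framed map also comes from $S^\circ$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
The components of classes of order 1, 2 or 3 are components of $\Sel_{2,d}$ or $\Sel_{3,d}$, so they are unirational by Theorem \ref{classical}. By Theorem \ref{components}, there are six other components.

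Let $(\nu_2,\nu_3)\in\{0,1\}\times\{0,1,2\}$. As $d\ge7\ge3\nu_2+2\nu_3$, we may write $d-3\nu_2-2\nu_3=6r+\nu_6$, with $r\ge0$ and $0\le\nu_6<6$. Lemmas \ref{dominant} and \ref{primitive} then attach to $(\nu_2,\nu_3)$ a unirational component of classes of order 6.

Suppose that two pairs give the same component. The images of the two parametrizations are dense constructible subsets, so they share a point. This point determines a map $\bP^1\to\cS_6\subset\cB$ up to isomorphism, and hence a bundle $\cP$ on $\Sigma\times\bP^1$. By Proposition \ref{parametrization}(iii), the numbers $\nu_2$ and $\nu_3$ can be read off from $R^1\pi_*\ad\cP$, which is unaffected by translation of $t$. So the two pairs are equal. The six pairs therefore give all six components.
\end{proof}

\end{document}
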